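\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=28mm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\bV}{\mathbf V}
\newcommand{\bK}{\mathbf K}
\newcommand{\sB}{\mathsf B}
\newcommand{\sH}{\mathsf H}
\newcommand{\sM}{\mathsf M}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\nnz}{\operatorname{nnz}}
\newcommand{\HS}{\mathrm{HS}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Compression of harmonically averaged operators]{Optimal Sparse Compression of Harmonically Averaged Elliptic Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how sparse the inverse of the expected solution operator of a random elliptic equation is. If a finite element space has $N$ unknowns in total and $n$ per correlation cell, then relative accuracy $\delta$ in the energy norm is achieved with $N\min\{\delta^{-2},n^{4/5}\delta^{-2/5}\}$ non-zero entries up to logarithmic factors, and in general no fewer suffice. The law of the coefficient need not be stationary, and the contrast is arbitrary. The proof rests on a weighted decay estimate that extends the Bourgain--Spencer phenomenon to media which have no homogenized coefficient.
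\end{abstract}
\maketitle

\section{Introduction}
Let $\boldsymbol{\cA}(\omega)=-\operatorname{div}(a(\omega)\nabla\bullet)$ be a random elliptic operator on a bounded domain $D\subset\R^d$, $d\ge2$. The expected response to all deterministic loads is encoded in one deterministic operator, the harmonic average
\[
\cA:=\big(\E[\boldsymbol{\cA}^{-1}]\big)^{-1}.
\]
Every realization is local, but $\cA$ is not. Accordingly, the $N\times N$ finite element stiffness matrices $\mathsf S(\omega)$ are sparse, while $\sH:=(\E[\mathsf S^{-1}])^{-1}$ is in general dense.

Feischl and Peterseim \cite{FP} showed that, whatever the law of $a$, the operator $\cA^{-1}$ is approximated to accuracy $\delta$ in $\mathcal L(L^2(D))$ by a matrix with about $\delta^{-d}$ entries. This is an absolute error bound, which discards the scales below $\delta$ and does not describe $\cA$ itself. The quasi-local effective models of \cite{GP,FGP} likewise approximate expected solutions on a coarse scale.

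What is known about the locality of $\cA$ concerns stationary media on the whole space. There $\cA=-\operatorname{div}B\nabla$ with a convolution operator $B$, and the Bourgain--Spencer conjecture predicts that the kernel of $B$ decays almost like $|x|^{-3d}$; see \cite{DGL}. For i.i.d.\ lattice coefficients of small contrast, Bourgain \cite{Bou} obtained an exponent close to $2d$, Kim and Lemm \cite{KL} one close to $3d$, and Bhagwati and Lemm \cite{BL} exactly $3d$. A continuum version at small contrast is in \cite{DLP}. At arbitrary contrast, Duerinckx \cite{Due} established half of the conjectured order of accuracy for Gaussian fields, and Conlon and Dabkowski \cite{CD} obtained an exponent slightly above $d$. None of these results applies to a bounded domain or to a law that varies in space.

This paper determines the sparsity of $\sH$ in that generality. We look for a symmetric matrix $\sM$ with
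\begin{equation}\label{e:goal}
(1-\delta)\sH\le\sM\le(1+\delta)\sH .
\end{equation}
Solving with $\sM$ gives the expected finite element solution for every load, with relative error $\mathcal O(\delta)$ in the energy norm. If each correlation cell of $a$ carries $n$ unknowns, we show that up to logarithmic factors
\[
\sigma(n,\delta):=\min\big\{\delta^{-2},\;n^{4/5}\delta^{-2/5}\big\}
\]
entries per unknown are sufficient (Theorem~\ref{t:main}) and in general necessary (Theorem~\ref{t:lower}). The exponents do not depend on the dimension or the contrast. Arbitrary laws, as in \cite{FP}, correspond to $n\simeq N$, and for them the Monte Carlo exponent $2$ is the right one. If the coefficient decorrelates on the scale of the mesh, the exponent drops to $2/5$.
\medskip

The main obstacle is that the decay $|x-y|^{-3d}$ is false without stationarity (Remark~\ref{r:corner}). We prove instead that the interaction of two cells $x,y$ at distance of order $R$ is at most $(\mu_R(x)\mu_R(y))^{3/2}$, up to logarithms. The weights $\mu_R$ are deterministic and have mass at most one in each dyadic cube of side $R$ (Theorem~\ref{t:kernel}). They may concentrate near corners or singularities of the medium, but they cannot be large at many cells, which is enough for compression.

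We represent $B$ through an elliptic problem for random functions of mean zero (see Section~\ref{s:local}). This is the Schur complement point of view of \cite{Bou}, but we use no perturbation series. Solutions of that problem satisfy a weighted Lipschitz estimate (see Section~\ref{s:weights}), which replaces the large-scale regularity theory of stationary media \cite{AS,GNO}. It combines two known ideas: the compactness of families of harmonic functions \cite{BH,CGO}, and variance bounds by resampling \cite{NS,GO}. Resampling on nested cubes then produces three factors $\mu_R^{1/2}$ at each of the two cells (see Section~\ref{s:decay}). These play the role of the three long steps in the path expansion of \cite{KL}. Entrywise sampling \cite{AM,DZ} turns the decay into a sparse matrix (see Section~\ref{s:sparse}), and Section~\ref{s:lower} proves optimality.
\medskip

We now fix the setting. Let $D$ be a bounded Lipschitz polytope. Let $a$ be a measurable random field of symmetric matrices with eigenvalues in $[\gamma_{\min},\gamma_{\max}]$, where $0<\gamma_{\min}<\gamma_{\max}<\infty$. We say that $a$ has \emph{range} $\varepsilon$ if there are independent random elements $\omega_z$, $z\in\Z^d$, such that the restriction of $a$ to the cell $\varepsilon(z+[0,1)^d)$ is a function of $(\omega_{z'})_{|z'-z|_\infty\le1}$. Both the laws of the $\omega_z$ and these functions may depend on $z$ in any way. Examples are independent values on the elements of a mesh, and local functions of a Poisson process or of white noise, on top of any rough deterministic background. Every law has range $\operatorname{diam}D$.

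The space $V$ is either $H^1_0(D)$, in which case we put $h=0$, or its subspace of piecewise affine functions on a shape-regular, quasi-uniform simplicial mesh of width $h\le\varepsilon$. In the second case $N:=\dim V$ and $n:=(\varepsilon/h)^d$. We regard $\boldsymbol{\cA}(\omega)$ and $\cA$ as maps from $V$ to $V^*$. All constants, including those hidden in $\lesssim$, depend only on $d$, $\gamma_{\min}$, $\gamma_{\max}$, the mesh regularity and $D$ up to dilation.

\section{Centered local problems}\label{s:local}
In Sections~\ref{s:local}--\ref{s:sparse} we rescale so that $\varepsilon=1$. Functions in $V$ are extended by zero, and $a$ by $\gamma_{\min}I$. Cubes are parallel to the axes, $\lambda U$ is the concentric dilate of a cube $U$, and $V(U)$ consists of the functions in $V$ that vanish outside $U$. We write $(\cdot,\cdot)$ and $\|\cdot\|_U$ for the $L^2$ product and norm, and $u_U$ for the mean value. Throughout, $U$ is a cube of side $r\ge C_0h$, with $C_0$ a large constant. We use one property of $D$: every cube centered outside $D$ has a fixed fraction of its volume outside $D$.

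For a Lipschitz function $\chi$ with values in $[0,1]$, let $\chi\odot v$ be the product $\chi v$ if $h=0$, and its nodal interpolant otherwise. Subtracting a value of $\chi$ and using the inverse inequality gives, on each element $T$,
\begin{equation}\label{e:comm}
\|\nabla(\chi\odot v)-\chi\nabla v\|_T\lesssim\|\nabla\chi\|_{L^\infty(T)}\|v\|_T .
\end{equation}
We also have $\sup_T\chi\,\|\nabla v\|_T\lesssim\|\chi\nabla v\|_T+\|\nabla\chi\|_\infty\|v\|_T$. Applying \eqref{e:comm} to $\chi^2$ and $\chi$ therefore yields the Caccioppoli inequality
\begin{equation}\label{e:cacc}
(a\nabla v,\nabla(\chi^2\odot v))=0\quad\Longrightarrow\quad
\|\chi\nabla v\|+\|\nabla(\chi\odot v)\|\lesssim\|\nabla\chi\|_\infty\|v\|_Z,
\end{equation}
where $Z$ is the $h$-neighborhood of $\operatorname{supp}\nabla\chi$. For a fixed realization, $u\in V$ is called \emph{harmonic} in $U$ if $(a\nabla u,\nabla v)=0$ for all $v\in V(U)$. We denote the Schatten classes by $\mathcal S^p$ and the Hilbert--Schmidt norm by $\|\cdot\|_\HS$.

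\begin{lemma}\label{l:det}
There is a linear map $\cC\colon V\to V(U)$, independent of $a$, with $\nabla\cC u=\nabla u$ on $\frac34U$ and $\|\nabla\cC u\|\lesssim\|\nabla u\|_U$. Moreover, for fixed $\lambda<1$ and some $\alpha\in(0,\frac12]$, harmonic functions in $U$ have the following properties.
\begin{enumerate}
\item[(a)] $\|\nabla u\|_{\lambda U}\lesssim r^{-1}\|u-u_U\|_U$.
\item[(b)] $\|\nabla u\|_{(s/r)U}\lesssim(s/r)^\alpha\|\nabla u\|_U$ for $h\le s\le r$. This remains true if $V$ is replaced by $V(U_0)$ for any cube $U_0$.
\item[(c)] The restriction $\nabla u|_U\mapsto\nabla u|_{\lambda U}$ has Hilbert--Schmidt norm $\lesssim1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $\lambda<\lambda'<1$ and a cut-off $\chi$ with $|\nabla\chi|\lesssim1/r$ that equals one on the $h$-neighborhood of $\lambda U$, and whose support has its $h$-neighborhood in $\lambda'U$. If $\lambda'U\subset D$, put $m=u_U$. Otherwise put $m=0$; then $u$ vanishes on a fixed fraction of $U$, so $\|u\|_U\lesssim\|u-u_U\|_U$. Now (a) is \eqref{e:cacc} for $v=u-m$. With $\lambda=\frac34$, the map $\cC u:=\chi\odot(u-m)$ has the stated properties by \eqref{e:comm} and Poincar\'e's inequality.

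For (b), let $q$ be a concentric cube of side at least $C_0h$ with $\Lambda q\subset U$, where $\Lambda$ is a large constant. Let $\chi=1$ on $2q$ and $\chi=0$ outside $3q$. If $4q\subset D$, let $m$ be the mean of $u$ on $\Lambda q\setminus q$. Otherwise let $m=0$; then $u$ vanishes on a fixed fraction of $\Lambda q\setminus q$. Testing with $\chi\odot(u-m)$ gives $\|\nabla u\|_q^2\lesssim\|\nabla u\|^2_{\Lambda q\setminus q}$. Hence $\|\nabla u\|_q\le\rho\|\nabla u\|_{\Lambda q}$ with $\rho<1$, and we iterate. For $V(U_0)$, use $D\cap U_0$ in place of $D$.

The map $\nabla u|_U\mapsto r^{-1}(u-u_U)|_U$ has singular values $\lesssim i^{-1/d}$. By (a), the restriction in (c) is thus bounded in $\mathcal S^{2d}$. Factoring it into $d$ such restrictions proves (c).
\end{proof}

For random functions we write $\langle\cdot,\cdot\rangle:=\E(\cdot,\cdot)$ and $\nn{\cdot}_U^2:=\E\|\cdot\|_U^2$, and we define
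\[
\bV(U):=\{w\in L^2(\Omega;V(U)):\E w=0\}.
\]
An omitted $U$ stands for the whole domain. A \emph{copy} is a random field $b$ with the law of $a$, possibly on an enlarged probability space. We call $w\in\bV$ a \emph{$b$-solution} in $U$ if $\langle b\nabla w,\nabla v\rangle=0$ for all $v\in\bV(U)$. Since $\cC$ and $\chi\odot$ preserve the condition $\E w=0$, the estimates \eqref{e:cacc} and Lemma~\ref{l:det}(a) also hold for $b$-solutions, in the norms $\nn\cdot$.

For a random functional $F$, let $\bK^b_UF\in\bV(U)$ solve
\[
\langle b\nabla\bK^b_UF,\nabla v\rangle=\E[F(v)]\quad\text{for all }v\in\bV(U).
\]
Scalar functions act as $v\mapsto(g,v)$ and vector fields as $v\mapsto(F,\nabla v)$. On vector fields, $G_U^b:=\nabla\bK^b_U$ is self-adjoint. Let $K=K(\omega)\colon V(U)^*\to V(U)$ be the ordinary solution operator for the coefficient $b(\omega)$, and put $\bar K:=\E K$. The operator $\bar K$ is coercive, and substitution shows that
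\begin{equation}\label{e:K}
\bK^b_UF=KF-K\bar K^{-1}\E[KF].
\end{equation}
In particular, $\bK_U^b$ is also bounded with respect to the essential supremum over $\Omega$.

The \emph{averaged coefficient} is the operator on $L^2(D)^d$ given by
\[
B\varphi:=\E\big[a(\varphi-G^a(a\varphi))\big].
\]
It is symmetric, and $(B\varphi,\varphi)=\min_{v\in\bV}\langle a(\varphi+\nabla v),\varphi+\nabla v\rangle\ge\gamma_{\min}\|\varphi\|^2$. If $u=\boldsymbol{\cA}^{-1}f$ with $f$ deterministic, testing with $\bV$ gives $\nabla(u-\E u)=-G^a(a\nabla\E u)$, so $\E[a\nabla u]=B\nabla\E u$. Therefore
\begin{equation}\label{e:AB}
(\cA u)(v)=(B\nabla u,\nabla v)\quad\text{for all }u,v\in V.
\end{equation}

\begin{lemma}\label{l:green}
Let $w$ be a $b$-solution in $U$. Let $u\in\bV(U)$ satisfy $\langle b\nabla u,\nabla v\rangle=0$ for all $v\in\bV(U)$ that vanish on $\frac12U$. Then
\[
|\langle b\nabla u,\nabla\cC w\rangle|\lesssim r^{-1}\nn u_{U\setminus\frac12U}\,\nn{\nabla w}_U .
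\]
\end{lemma}
\begin{proof}
Let $\chi=0$ on $0.6U$ and $\chi=1$ outside $0.7U$. Then $u-\chi\odot u\in\bV(\frac34U)$, and $\nabla\cC w=\nabla w$ on $\frac34U$. So we may replace $u$ by $\chi\odot u$ on the left and apply \eqref{e:cacc}.
\end{proof}

Families of $a$-solutions are not compact in $L^2(\Omega\times U)$, but their mean fluxes are compact in the interior. The next lemma holds for every law.

\begin{lemma}\label{l:HS}
Let $\psi\mapsto w_\psi$ be a linear map from a Hilbert space to the $a$-solutions in $U$, with $\nn{\nabla w_\psi}_U\le M\|\psi\|$. Then $\psi\mapsto\E[a\nabla w_\psi]|_{\frac14U}$ has Hilbert--Schmidt norm $\lesssim M$. In particular, $\|1_{\frac14U}B1_{D\setminus U}\|_\HS\lesssim1$.
\end{lemma}
\begin{proof}
Choose equally spaced concentric cubes $\frac14U=U_0\subset\dots\subset U_{2d}=\frac12U$. For a deterministic field $\varphi\in L^2(U_0)^d$, put $u:=\bK_U^a(a\varphi)$ and
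\[
Y_k\varphi:=r^{-1}1_{U\setminus U_k}u\in L^2(\Omega\times U).
\]
By Lemma~\ref{l:green},
\[
|(\varphi,\E[a\nabla w_\psi])|=|\langle a\nabla u,\nabla\cC w_\psi\rangle|\lesssim M\nn{Y_{2d}\varphi}\,\|\psi\|.
\]
It thus suffices to show that $\|Y_{2d}\|_\HS\lesssim1$.

With $f:=\E[a(\nabla u-\varphi)]$, the equation for $u$ says that $u=K(a\varphi+f)$. Hence
\[
Y_{k+2}\varphi=r^{-1}1_{U\setminus U_{k+2}}K(a\varphi+1_{U_{k+1}}f)+r^{-1}1_{U\setminus U_{k+2}}K(1_{U\setminus U_{k+1}}f).
\]
For each $\omega$, the map $g\mapsto r^{-1}1_{U_{k+1}}\nabla K(1_{U\setminus U_{k+2}}g)$ is bounded in $\mathcal S^2$ by Lemma~\ref{l:det}(c). Taking adjoints, the first term is a Hilbert--Schmidt function of $\varphi$ with norm $\lesssim1$.

In the second term, \eqref{e:cacc} gives $\|f\|_{U\setminus U_{k+1}}\lesssim\nn{Y_k\varphi}$. The map $J_\omega:=r^{-1}K(\omega)$ from $L^2(U)^d$ to $L^2(U)$ is uniformly bounded in $\mathcal S^{2d}$. The induced map $J$ from deterministic fields to $L^2(\Omega\times U)$ satisfies $J^*J=\E[J_\omega^*J_\omega]$, so it is bounded in $\mathcal S^{2d}$ too. Since $Y_0$ is bounded, H\"older's inequality for Schatten norms shows inductively that $Y_{2i}$ is bounded in $\mathcal S^{2d/i}$ for $1\le i\le d$.

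For the last assertion, take $w_\psi=\bK^a(a\psi)$ with $\psi$ supported outside $U$.
\end{proof}

\section{Coefficient-adapted weights}\label{s:weights}
From now on we use that $a$ has range one. Put $\square_z:=z+(-2,2)^d$.

\begin{lemma}\label{l:conc}
Let $\eta:=\alpha/(4d+4)$ and let $r$ be large. For every copy $b$ and every $g\in L^\infty(\Omega;L^2(U))$ with $\E g=0$,
\[
\nn{\bK_U^bg-\bar Kg}\lesssim r^{2-\eta}\nn g+r^2e^{-r^\eta/2}\operatorname*{ess\,sup}\|g\| .
\]
\end{lemma}
\begin{proof}
For every realization and every $g\in L^2(U)$,
\begin{equation}\label{e:small}
\|\nabla Kg\|_{\square_z}\lesssim r^{1-\alpha/2}\|g\| .
\end{equation}
To see this, split $g$ into its parts inside and outside the cube of side $\sqrt r$ around $z$. The outer part is handled by Lemma~\ref{l:det}(b) and Friedrichs' inequality. The inner part has norm $\lesssim r^{3/4}\|g\|$ in $V(U)^*$, by H\"older's inequality and $\|v\|_{L^{2d/(d-1)}}\lesssim r^{1/2}\|\nabla v\|$.

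Let $K^z$ arise from $K$ by resampling $\omega_z$, which changes the coefficient only in $\square_z$. The resolvent identity, duality and \eqref{e:small} give $\|(K-K^z)F\|\lesssim r^{1-\alpha/2}\|\nabla KF\|_{\square_z}$. Hence, almost surely,
\begin{equation}\label{e:ES}
\sum_z\|(K-K^z)F\|^2\lesssim r^{2-\alpha}\|F\|_{V(U)^*}^2 .
\end{equation}
For deterministic $F$, the Efron--Stein inequality yields $\nn{(K-\bar K)F}\lesssim r^{1-\alpha/2}\|F\|_{V(U)^*}$. As $\E g=0$, we have $F(\E[Kg])=\langle(K-\bar K)F,g\rangle$, and so $\|\nabla\E[Kg]\|\lesssim r^{1-\alpha/2}\nn g$. The second term in \eqref{e:K} therefore has norm $\lesssim r^{2-\alpha/2}\nn g$.

It remains to show that $\|K-\bar K\|_{\mathcal L(L^2)}\lesssim r^{2-\eta}$ outside an event of probability $\lesssim e^{-r^\eta}$. We use the following fact \cite[Corollary~3]{BLM}: a function $X$ of independent variables with $\sum_z|X-X^z|^2\le v$ almost surely satisfies $\mathbb P(|X-\E X|>t)\le2e^{-t^2/4v}$. By \eqref{e:ES}, it applies to $X=(g_1,Kg_2)$ with $v\lesssim r^{4-\alpha}$, for any unit vectors $g_1,g_2$.

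Let $\Pi$ be the projection onto piecewise constants on $m^d$ congruent subcubes of $U$, where $m=\lceil r^\eta\rceil$. Poincar\'e's inequality and symmetry give $\|K-\Pi K\Pi\|\lesssim r^2/m$. Outside an event of probability $2m^{2d}\exp(-cr^{\alpha/2})$, all entries of $\Pi(K-\bar K)\Pi$ are at most $r^{2-\alpha/4}$. Its norm is then at most $m^dr^{2-\alpha/4}\lesssim r^{2-\eta}$.
\end{proof}

We fix a large power of two $R$. Until the end of Section~\ref{s:decay}, the cubes $U$ have sides between $(\log R)^{2/\eta}$ and $R$. A random field is \emph{tame} if its $L^2$ norm is almost surely at most $R^{C}$, and $w\in\bV$ is tame if $\nabla w$ is. Conditional expectations and, by \eqref{e:K}, the solution operators preserve tameness. The exponent $C$ will be increased only a bounded number of times.

We write $\nu$ for any quantity bounded by $C\exp(-c\log^2R)$, and $X\preceq Y$ for $X\le CY+\nu$. Such errors remain of the same type after multiplication by powers of $R$ and after taking square roots. In particular, $X^2\preceq XY$ implies $X\preceq Y$. For tame $g$, Lemma~\ref{l:conc} reads $\nn{\bK_U^bg-\bar Kg}\preceq r^{2-\eta}\nn g$. Put $\beta:=\eta/(9d+2)$.

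\begin{lemma}\label{l:weights}
Let $q$ run through a family of cubes of side $s\ge r^{1-\beta}$ such that the cubes $2q$ lie in $\frac14U$ and have bounded overlap. There are deterministic numbers $p(q)$ with
\[
\sum_qp(q)^2\lesssim1,\qquad(s/r)^{d/2}\le p(q)\lesssim(s/r)^\alpha,
\]
such that $\nn{\nabla w}_q\le p(q)\nn{\nabla w}_U+\nu$ for every copy $b$ and every tame $b$-solution $w$ in $U$.
\end{lemma}
\begin{proof}
Put $\Pi_qu:=1_{2q}(u-u_{2q})$, $O:=U\setminus\frac12U$, and $\tilde p(q):=(rs)^{-1}\|\Pi_q\bar K1_O\|_{\mathcal L(L^2)}$. By the inequalities of Jensen and Poincar\'e,
\[
\tilde p(q)^2\lesssim r^{-2}\,\E\|1_{2q}\nabla K1_O\|^2_{\mathcal L(L^2)}.
\]
The function $K(1_Og)$ is harmonic in $\frac12U$, and its gradient has norm $\lesssim r\|g\|$. Lemma~\ref{l:det}(b) gives $\tilde p(q)\lesssim(s/r)^\alpha$. Bounding operator norms by Hilbert--Schmidt norms, Lemma~\ref{l:det}(c) gives $\sum_q\tilde p(q)^2\lesssim1$.

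Now let $g:=\Pi_qw$. Since $w-\cC w$ is constant on $2q$, Lemmas~\ref{l:green} and~\ref{l:conc} show that
\[
\nn g^2=\langle g,\cC w\rangle=\langle b\nabla\bK^b_Ug,\nabla\cC w\rangle
\preceq\big(s\tilde p(q)+r^{1-\eta}\big)\nn g\,\nn{\nabla w}_U .
\]
Moreover $\nn{\nabla w}_q\lesssim s^{-1}\nn g$, and $r^{1-\eta}/s\le(s/r)^{d/2}$ by the choice of $\beta$. We may take $p(q):=C(\tilde p(q)+(s/r)^{d/2})$.
\end{proof}

The next lemma shows that resampling the inner part of a cube is hardly visible from outside.

\begin{lemma}\label{l:resample}
Let $b,b'$ be copies that agree outside $\frac12U$. Let $w$ be a tame $b$-solution and $w'$ a tame $b'$-solution in $U$. Then $u:=\bK_U^{b'}((b'-b)\nabla w)$ satisfies
\[
\nn u\preceq r^{1-\eta}\nn{\nabla w}_U,\qquad
|\langle(b'-b)\nabla w,\nabla w'\rangle|\preceq r^{-\eta}\nn{\nabla w}_U\nn{\nabla w'}_U .
\]
\end{lemma}
\begin{proof}
Regard $u$ as a load and put $v:=\bK_U^bu$ and $v':=\bK_U^{b'}u$. Then
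\begin{align*}
\nn u^2=\langle b'\nabla v',\nabla u\rangle&=\langle(b'-b)\nabla v',\nabla\cC w\rangle\\
&=\langle u,\cC w\rangle-\langle b\nabla v',\nabla\cC w\rangle=\langle b\nabla(v-v'),\nabla\cC w\rangle .
\end{align*}
Lemma~\ref{l:green} applies to $v-v'$, and $\nn{v-v'}\preceq r^{2-\eta}\nn u$ by Lemma~\ref{l:conc}. This proves the first bound. The second follows from $\langle(b'-b)\nabla w,\nabla w'\rangle=\langle b'\nabla u,\nabla\cC w'\rangle$ and Lemma~\ref{l:green}.
\end{proof}

We apply these lemmas on scales $r_0<\dots<r_J=R$. Put $r_{J-1}=R/64$ and $r_{J-2}=R/64^2$. Continue downwards by taking for $r_j$ the least power of two with $r_j^{1+\beta}\ge r_{j+1}$, as long as $r_j\ge(\log R)^{2/\eta}$. For large $R$,
\[
64\le r_{j+1}/r_j\le r_j^\beta,\qquad r_0\le(\log R)^C,\qquad J\lesssim\log\log R .
\]
For $x\in\Z^d$, let $Q_j=Q_j(x)$ be the cube of side $r_j$ centered at $x$, and let $\Delta_j(x)$ be the half-open dyadic cube of side $r_j/16$ containing $x$. Then
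\[
U:=8\Delta_{j+1}(x)\subset Q_{j+1},\qquad q:=32\Delta_j(x)\supset Q_j,\qquad2q\subset\tfrac14U.
\]
Let $p_j=p_j(x)$ be the number $p(q)$ from Lemma~\ref{l:weights}, and put $\pi_{jk}:=\prod_{j\le i<k}p_i$. We obtain $p_j\ge(r_j/r_{j+1})^{d/2}$ and, for tame $b$-solutions in $Q_k$,
\begin{equation}\label{e:lip}
\nn{\nabla w}_{Q_j}\le\pi_{jk}\nn{\nabla w}_{Q_k}+\nu\qquad(j\le k).
\end{equation}
The number $p_j(x)$ depends only on $\Delta_j(x)$. Summing one scale at a time gives $\sum_{x\in X}\pi_{0J}(x)^2\lesssim r_0^dC^J$ for every dyadic cube $X$ of side $R$. Also $R^{-d/2}\le\pi_{0J}\le C^J(r_0/R)^\alpha$. For a suitable constant $C_1$, the weights $\mu_R(x):=(\log R)^{-C_1}\pi_{0J}(x)^2$ therefore satisfy
\begin{equation}\label{e:mu}
\sum_{x\in X\cap\Z^d}\mu_R(x)\le1,\qquad\mu_R(x)\le R^{-2\alpha}.
\end{equation}

\section{Decay of the averaged coefficient}\label{s:decay}
We enlarge the probability space by independent copies $\omega_z'$ of the $\omega_z$. The coefficient $a$ still depends only on the unprimed variables, so $B$ is unchanged. For fixed $x$, put $I_j:=\{z:|z-x|_\infty\le r_j\}$. Let $P_j$ be the conditional expectation given $(\omega_z,\omega'_z)_{z\in I_j}$, and let $\theta_j$ exchange $\omega_z$ and $\omega'_z$ for $z\in I_j$. The map $\theta_j$ is a unitary involution that commutes with every $P_k$. It maps $a$-solutions to $a_j$-solutions, where $a_j:=\theta_ja$.

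For $b\in\{a,a_j\}$, the restriction $b|_{Q_k}$ depends only on the variables in $I_k$. Thus $P_k$ commutes with $G^b_{Q_k}$ and preserves $b$-solutions in $Q_k$. Since $a_j=a$ outside $4Q_j\subset\frac12Q_{j+1}$, Lemma~\ref{l:resample} and \eqref{e:lip} give
\begin{equation}\label{e:kappa}
|\langle(a_j-a)\nabla w,\nabla w'\rangle|\preceq\kappa_{jk}\nn{\nabla w}_{Q_k}\nn{\nabla w'}_{Q_k},\qquad\kappa_{jk}:=r_j^{-\eta}\pi_{j+1,k}^2,
\end{equation}
whenever $j<k$, $w$ is a tame $a$-solution in $Q_k$, and $w'$ is a tame $a_j$-solution in $Q_k$.

A field $\Xi$ is \emph{solenoidal} in $Q_J$ if $\langle\Xi,\nabla v\rangle=0$ for all $v\in\bV(Q_J)$. Consider tame fields $\Xi$ with $\nn\Xi\le1$ that vanish outside $Q_J$ and depend only on the variables in $I_J$. A \emph{probe} at $x$ is either such a field, or it is $\kappa_{jJ}^{-1}(1-\theta_j)\Xi$ for such a field $\Xi$ that is solenoidal in $Q_J$ and some $j<J$.

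The following lemma is the core of the argument. Conditioning on the variables near $x$ improves the factor $\pi_{0J}$ in \eqref{e:lip} to its cube.

\begin{lemma}\label{l:key}
Let $w$ be a tame $a$-solution in $Q_J$ that does not depend on $(\omega'_z)_{z\in I_J}$. Then there is a probe $\Theta$ at $x$ with
\[
\nn{\nabla P_0w}_{Q_0}\lesssim\pi_{0J}^3\big(|\langle\Theta,\nabla w\rangle|+R^{-2d}\big).
\]
\end{lemma}
\begin{proof}
Put $w_k:=P_kw$ and $e_k:=\nn{\nabla w_k}_{Q_k}$. We derive a recursion for the $e_k$. Fix $1\le j<J$. For $k>j$, write
\[
G_k:=G^{a_j}_{Q_k},\qquad u_k:=(1-\theta_j)w_k,\qquad F_k:=(a_j-a)\nabla w_k .
\]
Since $w_k$ is an $a$-solution and $\theta_jw_k$ is an $a_j$-solution in $Q_k$, the field
\[
\zeta_k:=\nabla u_k-G_kF_k
\]
is the gradient of an $a_j$-solution in $Q_k$. The commutation properties above give, for $j<k<J$,
\[
\zeta_k=P_k(\zeta_{k+1}+Y_k),\qquad Y_k:=(G_{k+1}-G_k)F_{k+1}.
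\]
The field $Y_k$ is also the gradient of an $a_j$-solution in $Q_k$. Hence $\langle a_jY_k,Y_k\rangle=\langle F_{k+1},Y_k\rangle$, and \eqref{e:kappa} yields $\nn{Y_k}\preceq\kappa_{jk}e_{k+1}$. Together with \eqref{e:lip}, this shows
\[
\nn{\zeta_k}_{Q_k}\le p_k\nn{\zeta_{k+1}}_{Q_{k+1}}+C\kappa_{jk}e_{k+1}+\nu .
\]
Put $Z_j:=\kappa_{jJ}^{-1}\nn{\zeta_J}_{Q_J}$. By iteration,
\begin{equation}\label{e:zeta}
\nn{\zeta_{j+1}}_{Q_{j+1}}\preceq r_j^{-\eta}\Big(\pi_{j+1,J}^3Z_j+\sum_{k=j+1}^{J-1}\pi_{j+1,k}^3e_{k+1}\Big).
\end{equation}

Here the condition $\E w=0$ becomes decisive. The function $\theta_jw_{j+1}$ has mean zero and is independent of $(\omega_z)_{z\in I_j}$. So $w_j$ is the conditional expectation of $u_{j+1}$ given these variables. By Lemma~\ref{l:det}(a) for $w_j$ in $Q_j$,
\[
e_{j-1}\lesssim r_j^{-1}\nn{u_{j+1}-(u_{j+1})_{Q_{j+1}}}_{Q_{j+1}}
\preceq\frac{r_{j+1}}{r_j}\big(r_j^{-\eta}e_{j+1}+\nn{\zeta_{j+1}}_{Q_{j+1}}\big).
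\]
In the last step we split $\nabla u_{j+1}=G_{j+1}F_{j+1}+\zeta_{j+1}$. The first part is estimated by Lemma~\ref{l:resample}, and the second by Poincar\'e's inequality.

Define $f_k:=(r_k/r_{k-1})^{3d/2}\pi_{kJ}^{-3}e_k$, with $r_{-1}:=r_0$. The lower bound on $p_k$ gives $\pi_{j+1,k}^3e_{k+1}\le\pi_{j+1,J}^3f_{k+1}$, and clearly $e_{j+1}\le\pi_{j+1,J}^3f_{j+1}$. Furthermore,
\[
\Big(\frac{r_{j-1}}{r_{j-2}}\Big)^{3d/2}(p_{j-1}p_j)^{-3}\,\frac{r_{j+1}}{r_j}\le r_j^{(9d/2+1)\beta}=r_j^{\eta/2}.
\]
Inserting \eqref{e:zeta}, we arrive at
\[
f_{j-1}\preceq r_j^{-\eta/2}\Big(Z_j+\sum_{k>j}f_k\Big)\qquad(1\le j<J).
\]
The two top ratios of scales are bounded, so $f_{J-1}+f_J\lesssim e_J$. As $\sum_jr_j^{-\eta/2}\lesssim1/\log R$, we can sum over $j$ and absorb the remaining $f_k$. The result is
\[
e_0\preceq\pi_{0J}^3M,\qquad M:=\max\{e_J,Z_1,\dots,Z_{J-1}\}.
\]

If $M\le R^{-2d}$, take $\Theta=0$. Otherwise it suffices to find a probe with $\langle\Theta,\nabla w\rangle\gtrsim M$. If $M=e_J$, take $1_{Q_J}\nabla w_J/e_J$. If $M=Z_j$, let $\Xi$ be the normalization of $1_{Q_J}a_j\zeta_J$. This field is solenoidal in $Q_J$, so
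\[
\langle(1-\theta_j)\Xi,\nabla w\rangle=\langle\Xi,\nabla u_J\rangle=\langle\Xi,\zeta_J\rangle\gtrsim\kappa_{jJ}Z_j .
\]
In both cases we have divided by a number $\gtrsim R^{-4d}$, which preserves tameness.
\end{proof}

\begin{lemma}\label{l:probes}
If $|x-y|_\infty\ge4R$, then any probes $\Theta_x$ at $x$ and $\Theta_y$ at $y$ satisfy $|\langle\Theta_x,G^a\Theta_y\rangle|\lesssim1$.
\end{lemma}
\begin{proof}
This is clear if neither probe contains a difference. Let $\Xi_x,\Xi_y$ be the underlying fields. Denote by $\theta,\kappa$ the exchange and the factor in $\Theta_x$, and by $\theta',\kappa'$ those in $\Theta_y$, whenever they occur. For $i,i'\in\{0,1\}$, let $G^{ii'}$ be the conjugate of $G^a$ by $\theta^i\theta'^{\,i'}$. It is the operator for the coefficient $\theta^i\theta'^{\,i'}a$, which equals $\theta^ia$ on $Q_J(x)$.

Let $F,F'$ be tame and solenoidal in $Q_J(x)$. The resolvent identity and \eqref{e:kappa} give
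\begin{equation}\label{e:single}
|\langle F,(G^{0i'}-G^{1i'})F'\rangle|=|\langle G^{1i'}F,(\theta a-a)G^{0i'}F'\rangle|\preceq\kappa\nn F\,\nn{F'}.
\end{equation}
The same holds with the roles of $x$ and $y$ exchanged. Since $\theta\Xi_y=\Xi_y$, we have
\[
\langle(1-\theta)\Xi_x,G^a\Xi_y\rangle=\langle\Xi_x,(G^{00}-G^{10})\Xi_y\rangle .
\]
So \eqref{e:single} settles the case of one difference.

For two differences, put $L^i:=G^{i0}-G^{i1}$. Subtracting the identities in \eqref{e:single} for $i'=0$ and $i'=1$, we find
\begin{align*}
\langle(1-\theta)\Xi_x,G^a(1-\theta')\Xi_y\rangle
&=\langle\Xi_x,(G^{00}-G^{10}-G^{01}+G^{11})\Xi_y\rangle\\
&=\langle L^1\Xi_x,(\theta a-a)G^{00}\Xi_y\rangle+\langle G^{11}\Xi_x,(\theta a-a)L^0\Xi_y\rangle .
\end{align*}
In each product on the right, the first field is the gradient of a $\theta a$-solution in $Q_J(x)$ and the second that of an $a$-solution. Fields supported in $Q_J(x)$ are solenoidal in $Q_J(y)$. Testing with them in the version of \eqref{e:single} at $y$ gives
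\[
\nn{L^1\Xi_x}_{Q_J(x)}+\nn{L^0\Xi_y}_{Q_J(x)}\preceq\kappa'.
\]
By \eqref{e:kappa}, both products are $\preceq\kappa\kappa'$. The errors $\nu$ are harmless because $\kappa,\kappa'\ge R^{-d-1}$.
\end{proof}

\begin{theorem}\label{t:kernel}
Let $a$ have range one, and let $V$ be $H^1_0(D)$ or a finite element space with $h\le1$. There is a constant $R_0$ such that, for every power of two $R\ge R_0$, the weights $\mu_R$ satisfy \eqref{e:mu} and
\[
\|1_{\square_x}B1_{\square_y}\|_\HS\lesssim(\log R)^C\big(\mu_R(x)\mu_R(y)\big)^{3/2}\qquad\text{for }|x-y|_\infty\ge4R .
\]
\end{theorem}
\begin{proof}
Let $\varphi$ be supported in $\square_y$ with $\|\varphi\|=1$, and put $w:=\bK^a(a\varphi)$. Lemma~\ref{l:key} at $x$ provides a probe $\Theta_x$ for $w$. The function $\tilde w:=\bK^a\Theta_x$ satisfies the hypotheses of Lemma~\ref{l:key} at $y$, which provides a probe $\Theta_y$. The field $a\varphi$ is supported in $Q_0(y)$ and is invariant under the projection $P_0$ at $y$. With Lemma~\ref{l:probes}, we obtain
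\[
|\langle\Theta_x,\nabla w\rangle|=|\langle\nabla\tilde w,a\varphi\rangle|
\lesssim\pi_{0J}(y)^3\big(|\langle\Theta_y,G^a\Theta_x\rangle|+R^{-2d}\big)\lesssim\pi_{0J}(y)^3 .
\]
Since $R^{-2d}\le\pi_{0J}(y)^3$, it follows that $\nn{\nabla P_0w}_{Q_0(x)}\lesssim\pi_{0J}(x)^3\pi_{0J}(y)^3$, where $P_0$ is now taken at $x$. On $\square_x\subset\frac14Q_0(x)$ we have $B\varphi=-\E[a\nabla P_0w]$. Lemma~\ref{l:HS}, applied to $\varphi\mapsto P_0w$, concludes the proof.
\end{proof}

\begin{remark}
Let $V=H^1_0(D)$, and let $a$ be the restriction to $D$ of a field of range one whose law is invariant under integer shifts. Suppose that $Q_J(x)$ and $Q_J(y)$ lie in $D$. The dyadic grids used at $x$ and at $y$ may be shifted independently, and a shift has the same effect on the weight as moving the point. By \eqref{e:mu}, some shift gives $\mu_R\le R^{-d}$. Theorem~\ref{t:kernel} then yields the Bourgain--Spencer rate $R^{-3d}(\log R)^C$ at every contrast, uniformly in the size of $D$.
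\end{remark}

\section{Sparse operator compression}\label{s:sparse}
We use the following sampling result \cite[Theorem~1]{DZ}. For every matrix $\mathsf X$ with at most $k$ rows and $k$ columns, and every $\tau>0$, there is a matrix $\tilde{\mathsf X}$ with
\begin{equation}\label{e:DZ}
\|\mathsf X-\tilde{\mathsf X}\|_2\le\tau,\qquad\nnz(\tilde{\mathsf X})\lesssim k\log(2k)\,\|\mathsf X\|_\HS^2\,\tau^{-2}.
\end{equation}

\begin{theorem}\label{t:main}
Let $a$ have range $\varepsilon\ge h>0$ and let $n=(\varepsilon/h)^d$. For every $\delta\in(0,\frac12)$ there is a symmetric matrix $\sM$ that satisfies \eqref{e:goal} and
\[
\nnz(\sM)\lesssim N\min\big\{\delta^{-2},\,n^{4/5}\delta^{-2/5}\big\}\,\big(\log(n/\delta)\big)^C .
\]
The constants depend only on $d$, $\gamma_{\min}$, $\gamma_{\max}$, the mesh regularity and the shape of $D$.
\end{theorem}
\begin{proof}
Let $\sB$ be the Galerkin matrix of $B$ in the elementwise $L^2$-orthonormal basis of piecewise constant vector fields. By \eqref{e:AB}, $\sH=\mathsf D^T\sB\mathsf D$, where the gradient matrix $\mathsf D$ has at most $d+1$ entries per row. Since $\sB\ge\gamma_{\min}$, it suffices to find a sparse $\tilde\sB$ with $\|\sB-\tilde\sB\|_2\le\gamma_{\min}\delta$. We then symmetrize $\tilde\sB$ and set $\sM:=\mathsf D^T\tilde\sB\mathsf D$.

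We locate each element at its barycenter. Two dyadic cubes of side $\ell$ are \emph{near} if their distance in the maximum norm is less than $4\ell$. Let $\ell_0$ be the least power of two above $C_0h$. We keep the $\mathcal O(N)$ entries that belong to near cubes of side $\ell_0$. Every other entry lies in exactly one block $\sB_{XY}$, where $X$ and $Y$ have side $\ell\ge\ell_0$ and are not near, while their parents are near.

On level $\ell$ there are $\lesssim N(h/\ell)^d$ blocks, each with $\lesssim(\ell/h)^d$ rows and columns. Each cube occurs in a bounded number of blocks. So the error in the spectral norm on a level is bounded by a constant times the largest error in one of its blocks.

Lemma~\ref{l:HS} with $U=8X$ gives $\|\sB_{XY}\|_\HS\lesssim1$ on all levels. For $\ell\ge R_0$, Theorem~\ref{t:kernel} with $R=\ell$ and \eqref{e:mu} give $\|\sB_{XY}\|_\HS\lesssim\ell^{-3\alpha}$. Dropping all levels $\ell>C\delta^{-1/\alpha}$ thus causes an error of at most $\gamma_{\min}\delta/2$. There remain $\lesssim L:=1+\log(n/\delta)$ levels. It is enough to approximate each of their blocks to accuracy $c\delta/L$ with $\lesssim(\ell/h)^d\sigma(n,\delta)L^C$ entries.

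If $n\ge\delta^{-2}$, then $\sigma(n,\delta)=\delta^{-2}$, and this follows directly from \eqref{e:DZ}.

Let $n<\delta^{-2}$. On the levels $\ell<R_0$ we keep all entries. This costs $\lesssim n\le\sigma(n,\delta)$ entries per row. For $\ell\ge R_0$, sort the cells $x$ of $X$ and of $Y$ into $\lesssim L$ classes according to
\[
m/2<\max\{\mu_\ell(x),\ell^{-d}\}\le m,\qquad m\in[\ell^{-d},1]\text{ dyadic}.
\]
By \eqref{e:mu}, class $m$ contains at most $4/m$ cells of either cube, and each cell carries $\lesssim n$ indices. Consider the submatrix of two classes $m\le m'$. It has $\lesssim n^2/(mm')$ entries and $\lesssim n/m$ rows and columns. By Theorem~\ref{t:kernel}, its squared Hilbert--Schmidt norm is $\lesssim L^C(mm')^2\le L^Cm'^4$.

We either keep this submatrix or apply \eqref{e:DZ} with $\tau=c\delta/L^3$, whichever is cheaper. The number of entries is then
\[
\lesssim L^C\,\frac nm\,\min\Big\{\frac n{m'},\frac{m'^4}{\delta^2}\Big\}
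\le L^C\,\frac nm\Big(\frac n{m'}\Big)^{4/5}\Big(\frac{m'^4}{\delta^2}\Big)^{1/5}
=L^C\,\frac nm\,n^{4/5}\delta^{-2/5}.
\]
Since $n/m\le n\ell^d=(\ell/h)^d$, summation over the pairs of classes concludes the proof.
\end{proof}

The matrix $\sM$ is spectrally equivalent to the stiffness matrix of the Laplacian. Any optimal preconditioner for the latter therefore gives the expected solution for a new load after $\mathcal O(|\log\delta|)$ multiplications by $\sM$. Theorem~\ref{t:main} concerns the size of this representation. We make no claim about the optimal cost of assembling it, or about the optimal power of the logarithm.

\section{Lower bounds}\label{s:lower}
The bound of Theorem~\ref{t:main} cannot be improved by any choice of the sparsity pattern or of the entries.

\begin{theorem}\label{t:lower}
Let $D=(0,1)^d$ carry the Kuhn triangulation of a uniform grid. Let $n\ge1$ and $\delta\in(0,\frac12)$. For all sufficiently small $h$, there is a coefficient of range $n^{1/d}h$ such that every symmetric matrix $\sM$ with \eqref{e:goal} satisfies
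\[
\nnz(\sM)\gtrsim N\min\big\{\delta^{-2},\,n^{4/5}\delta^{-2/5}\big\}\,|\log\delta|^{-C}.
\]
\end{theorem}
\begin{proof}
We use units in which the grid is part of $\Z^d$ and $\gamma_{\min}+\gamma_{\max}=2$. Call an edge $e=[x,x+\mathbf e_1]$ \emph{active} if $x_1$ is even, and put $d_e:=\delta_{x+\mathbf e_1}-\delta_x$. Every node lies on exactly one active edge. For an integer $k\le n^{1/d}$, partition $\Z^d$ into cubic blocks of $k^d$ nodes, and assign $e$ to the block of $x$. Give the blocks independent symmetric signs, and let $\xi_e$ be the sign of the block of $e$.

Each simplex has one edge parallel to $\mathbf e_1$. If this edge $e$ is active, put $a=I+t\xi_e\,\mathbf e_1\otimes\mathbf e_1$ on the simplex, and otherwise put $a=I$. For $|t|\le t_0:=\min\{\frac14,1-\gamma_{\min}\}$, this coefficient is admissible and has the required range. On a Kuhn simplex, $\partial_iu$ is the difference of $u$ along the edge parallel to $\mathbf e_i$. Hence
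\[
\mathsf S=\mathsf L+t\mathsf W,\qquad\mathsf W:=\sum_{e\text{ active}}\xi_ed_ed_e^T,
\]
where $\mathsf L$ is the $(2d+1)$-point Dirichlet Laplacian. The matrix $\mathsf K:=\mathsf L^{-1/2}\mathsf W\mathsf L^{-1/2}$ has norm at most one. Therefore
\[
\sH(t)=\mathsf L^{1/2}\Big(\sum_{i\ge0}t^{2i}\,\E[\mathsf K^{2i}]\Big)^{-1}\mathsf L^{1/2}
\]
is holomorphic and bounded by $6d$ for $|t|\le\frac12$. Its fourth Taylor coefficient is
\[
\sH_4=-\mathsf L^{1/2}\big(\E[\mathsf K^4]-\E[\mathsf K^2]^2\big)\mathsf L^{1/2}.
\]

We first show that $\sH_4$ has many entries of a definite size. Put $\Gamma_{ef}:=d_e^T\mathsf L^{-1}d_f$. Let $x,y$ be interior nodes whose active edges $e,f$ lie in different blocks. The covariance of $\xi_e\xi_g$ and $\xi_{g'}\xi_f$ is one if $g$ is in the block of $f$ and $g'$ is in the block of $e$, and it is zero otherwise. Thus
\begin{equation}\label{e:H4}
|(\sH_4)_{xy}|=\Big|\sum_{g\in\operatorname{block}(f)}\ \sum_{g'\in\operatorname{block}(e)}\Gamma_{eg}\Gamma_{gg'}\Gamma_{g'f}\Big|.
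\end{equation}
Each of the two blocks contains at least $k^d/3$ active edges.

The $\Gamma_{ef}$ are entries of the orthogonal projection onto discrete gradients. By monotonicity of these projections in the domain, they converge uniformly to their values on $\Z^d$ as the distance of $e$ from the boundary grows. The limit values are the Fourier coefficients of $\sin^2(\zeta_1/2)/\sum_i\sin^2(\zeta_i/2)$. Near the origin, this symbol differs from $\zeta_1^2/|\zeta|^2$ by a function with $d+1$ integrable derivatives, and elsewhere it is smooth. For edges that differ by the vector $z$, the limit is therefore
\[
c_d\,\frac{|z|^2-dz_1^2}{|z|^{d+2}}+\mathcal O(|z|^{-d-1}),\qquad c_d>0.
\]
Let $\rho\ge\rho_0$, with $\rho_0$ a large constant. Consider pairs of nodes far from the boundary with $\rho k\le|x-y|\le2\rho k$ and $|x_1-y_1|\le|x-y|/(4\sqrt d)$. For them, all factors in \eqref{e:H4} are positive and of order $(\rho k)^{-d}$. For small $h$, we have found $\gtrsim N(\rho k)^d$ entries of $\sH_4$ of modulus $\gtrsim k^{-d}\rho^{-3d}$.

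Next we transfer sparsity from $\sH(t)$ to $\sH_4$. Put $m:=\lceil|\log_2\delta|\rceil+4$, and let $s_0,\dots,s_m$ be the Chebyshev nodes in $[-t_0,t_0]$. The fourth coefficient of a polynomial $P$ of degree at most $m$ equals $\sum_i\lambda_iP(s_i)$. By Markov's inequality and the logarithmic bound on the Lebesgue constant, $\sum_i|\lambda_i|\lesssim m^9$. On $[-t_0,t_0]$, the Taylor polynomial of degree $m$ approximates $\sH(t)$ up to $\mathcal O(\delta)$. So if $\sM_i$ satisfies \eqref{e:goal} for $t=s_i$, then
\[
\Big\|\sH_4-\sum_i\lambda_i\sM_i\Big\|_2\le\delta':=Cm^9\delta .
\]

Suppose that $\sum_i\lambda_i\sM_i$ vanishes at half of the entries found above. Comparing with the Hilbert--Schmidt norm gives $N\delta'^2\gtrsim Nk^{-d}\rho^{-5d}$. This is impossible if $k^d\rho^{5d}=c\,\delta'^{-2}$ with $c$ small. We choose $k$ maximal subject to $k^d\le\min\{n,c\rho_0^{-5d}\delta'^{-2}\}$, and define $\rho\ge\rho_0$ by that equation. Then
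\[
(m+1)\max_i\nnz(\sM_i)\gtrsim N(\rho k)^d\simeq Nk^{4d/5}\delta'^{-2/5}\simeq N\sigma(n,\delta').
\]
Taking each $\sM_i$ as sparse as possible, we see that one of the coefficients with $t=s_i$ has the claimed property. If no such $k\ge1$ exists, then $\delta\gtrsim1$ and the bound $\nnz(\sM)\ge N$ suffices.
\end{proof}

\begin{remark}\label{r:corner}
The weights in Theorem~\ref{t:kernel} cannot be replaced by $R^{-d}$. Let $d=2$, let $D$ be a large L-shaped domain, and let $V=H^1_0(D)$. Take $a=I+t(\xi1_X+\xi'1_Y)$ with independent symmetric signs, where the cell $X$ touches the re-entrant corner and the cell $Y$ lies at distance of order $R$ from it. Let $\Gamma$ be the orthogonal projection onto $\nabla V$, and put $T:=1_X\Gamma1_Y$. As in \eqref{e:H4}, the fourth Taylor coefficient of $1_XB1_Y$ is $-TT^*T$. The Green function of the sector gives $\|T\|\gtrsim R^{-5/3}$ once $D$ is large enough. Interpolation with $m\simeq\log R$ then yields an admissible $t$ with $\|1_XB1_Y\|\gtrsim R^{-5}(\log R)^{-9}$, whereas the stationary rate is $R^{-6}$.
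\end{remark}

\end{document}
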